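\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}

\begin{document}

\title{A short proof of Lo's clique bound\\ for every minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lo proved a sharp lower bound on the number of $r$-cliques in a graph of order~$n$ and minimum degree $\delta\le 4n/5$, and conjectured that it holds for all~$\delta$.
We give a short proof of his theorem, including the description of the extremal graphs.
The proof needs no restriction on~$\delta$, so it also settles the conjecture.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $k_r(G)$ denote the number of $r$-cliques in a graph~$G$.
How small can it be when $G$ is dense?
For graphs of given order and size, the asymptotic answer is due to Razborov~\cite{Razborov} for $r=3$, to Nikiforov~\cite{Nikiforov} for $r=4$ and to Reiher~\cite{Reiher} for all~$r$.

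Our subject is $k_r(n,\delta)$, the least value of $k_r(G)$ when $G$ has order~$n$ and minimum degree~$\delta$, which was studied by Lo~\cite{Lo}.
Given integers $0<\delta<n$, define $\beta$, $b$, $p$ and~$\gamma$ by
\[
 b=\beta n=n-\delta,\qquad p=\lceil\beta^{-1}\rceil-1,\qquad n=(p+\gamma)b.
\]
Thus $0<\gamma\le1$.
This notation is fixed for the whole paper.
Lo gave the following construction.

\begin{dfn}\label{dfn:G}
Suppose that $n\delta$ is even.
A graph belongs to $\mathcal G(n,\beta)$ if it is the join of $p-1$ independent sets $V_1,\dots,V_{p-1}$ of size~$b$ and a $\gamma b$-regular graph on a set~$V_0$ of size $(1+\gamma)b$, where the graph on~$V_0$ has as few triangles as possible.
The pair $(n,\beta)$ is \emph{feasible} if this least number of triangles is zero.
\end{dfn}

For a feasible pair, each member of $\mathcal G(n,\beta)$ has exactly $h_rb^r$ cliques of order~$r$, where
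\begin{equation}\label{eqn:h}
 \sum_{r\ge0}h_rX^r=(1+X)^{p-1}\Big(1+(1+\gamma)X+\frac{\gamma(1+\gamma)}2X^2\Big).
\end{equation}
Whether or not the pair is feasible, put $g_r(\beta)=h_r\beta^r$, so that $g_r(\beta)n^r=h_rb^r$.

Lo~\cite[Conjecture~1.2]{Lo} conjectured that $k_r(n,\delta)\ge g_r(\beta)n^r$, and that for $3\le r\le p+1$ only the graphs above attain this bound.
The main theorem of~\cite{Lo} confirms this for $2n/3<\delta\le3n/4$.
That paper also treats $\delta\le2n/3$, $K_{p+2}$-free graphs, $r=p+1$, and $\beta$ close to $1/(p+1)$.
The range $3n/4<\delta\le4n/5$ takes a longer argument, which appears in Lo's thesis~\cite{LoThesis}.

More is known for triangles.
Chase~\cite{Chase} proved the conjecture of Gan, Loh and Sudakov~\cite{GLS} on the largest number of triangles in a graph of given maximum degree, and his proof was simplified by Chao and Dong~\cite{ChaoDong}.
Chase observed that, on taking complements, his theorem determines $k_3(n,\delta)$ asymptotically.
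Chen, Gong, Lu, Tu and Yuan~\cite{CGLTY} recently adapted his argument to obtain an exact result, which yields Lo's conjecture for triangles in regular graphs.

\section{Main results}\label{sec:main}

We prove Lo's theorem by an argument that is the same for every~$p$.

\begin{thm}\label{thm:main}
Let $G$ be a graph of order~$n$ with minimum degree at least $\delta=(1-\beta)n$.
Then
\[
 k_r(G)\ge g_r(\beta)n^r
\]
for every positive integer~$r$.
When $3\le r\le p+1$, the bound is attained exactly when $(n,\beta)$ is feasible and $G\in\mathcal G(n,\beta)$.
\end{thm}

This is the full conjecture, and it contains Theorems~2.1--2.5 of~\cite{Lo}.
As in~\cite{Lo}, the bound comes from a stronger statement: the ratio $k_r(G)/(g_r(\beta)n^r)$ is non-decreasing for $2\le r\le p+1$ (Theorem~\ref{thm:ratio}).

The obstacle in Lo's proof is the presence of \emph{heavy} cliques, those with more common neighbours than occur in the construction.
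For $p=3$ he overcomes it by a case analysis of cliques on three, four and five vertices.
We need no such analysis.
We prove one inequality about the edges inside an arbitrary large set of vertices (Lemma~\ref{lma:edges}), and add it up over the common neighbourhoods of cliques.
That inequality follows from a bound on independent triples (Lemma~\ref{lma:key}), which has a short inductive proof.

The induction builds on the neighbourhood deletion argument of Chase~\cite{Chase}, in the form with repeated vertices used in~\cite{CGLTY}.
In the notation below, the inequality $\sigma\ge0$ and its equality case are Lemma~3.2 of~\cite{CGLTY}.
The new ingredients are the improvement to $\sigma\ge2W$ and Lemma~\ref{lma:edges}, which carries it to cliques of every order.
All the facts we use are proved here.

Section~\ref{sec:notation} contains notation and two elementary lemmas.
Theorem~\ref{thm:main} is deduced from Lemma~\ref{lma:key} in Section~\ref{sec:proof}, and that lemma is proved in Section~\ref{sec:key}.

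\section{Non-neighbours of a clique}\label{sec:notation}

From now on $G=(V,E)$ is as in Theorem~\ref{thm:main}, $\mathcal K_t$ is its set of $t$-cliques, and $k_t=|\mathcal K_t|$.
Say that $u$ \emph{misses}~$v$ if $uv\notin E$.
Each vertex misses itself, and misses at most $b$ vertices in all.
A \emph{block} is an independent set of size~$b$.
A vertex of a block misses nothing outside it, so distinct blocks are disjoint and each is completely joined to the rest of~$G$.

We measure sets in units of~$b$.
For $U\subseteq V$ and a function~$f$ on~$U$, write
\[
 \mu(U)=\frac{|U|}b\qquad\text{and}\qquad\int_Uf=\int_Uf(v)\,dv=\frac1b\sum_{v\in U}f(v),
\]
and call $\mu(U)$ the \emph{mass} of~$U$.
The common neighbourhood $N(Q)$ of a clique~$Q$, with $N(\emptyset)=V$, satisfies
\begin{equation}\label{eqn:link}
 \mu(N(Q))\ge p+\gamma-|Q|.
\end{equation}
In particular, every clique with at most $p$ vertices extends to a larger one.

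For a clique $T\subseteq U$, let $D_j(T,U)$ be the mass of the set of vertices in~$U$ that miss exactly $j$ vertices of~$T$, and let $D_j(T)=D_j(T,V)$.
For $T\in\mathcal K_t$, denote the excess in~\eqref{eqn:link} by
\[
 x(T)=D_0(T)-(p+\gamma-t).
\]
Our first lemma is a version of the count in \cite[Lemma~4.2]{Lo}.

\begin{lma}\label{lma:excess}
Every $T\in\mathcal K_t$ satisfies $D_2(T)\le x(T)$ and $t-D_1(T)\le2x(T)$.
Moreover, if $D_2(T)=x(T)$, then all vertices of~$T$ have degree~$\delta$.
\end{lma}

\begin{proof}
We have $\sum_jD_j(T)=p+\gamma$.
Also $\sum_jjD_j(T)\le t$, with equality only if all vertices of~$T$ have degree~$\delta$.
Hence
\[
 x(T)=t-\sum_{j\ge1}D_j(T)\ge\sum_{j\ge2}(j-1)D_j(T)\ge\sum_{j\ge2}D_j(T).
\]
Since $t-D_1(T)=x(T)+\sum_{j\ge2}D_j(T)$, all the assertions follow.
\end{proof}

We also need the ratio of consecutive~$h_t$ (compare \cite[Lemma~4.7]{Lo}).

\begin{lma}\label{lma:h}
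Let $2\le t\le p$ and $s=p+1-t$, and put
\[
 C=\binom t2+\frac{s(t-1)}\gamma+\frac{s(s+\gamma)}{\gamma(1+\gamma)}.
\]
Then
\[
 \frac{(t+1)h_{t+1}}{h_t}=p+\gamma-t+\frac{1-\gamma}C\binom t2.
\]
\end{lma}

\begin{proof}
Let $H(X)$ be the polynomial~\eqref{eqn:h}, and let $h^*=\frac{\gamma(1+\gamma)}2\binom{p-1}{t-2}$.
Differentiation gives
\[
 (1+X)H'-(p+\gamma)H=(1-\gamma)\frac{\gamma(1+\gamma)}2X^2(1+X)^{p-1},
\]
so $(t+1)h_{t+1}=(p+\gamma-t)h_t+(1-\gamma)h^*$.
It remains to note that, by~\eqref{eqn:h},
\[
 \binom t2\frac{h_t}{h^*}=\binom t2+\frac{st}\gamma+\frac{s(s-1)}{\gamma(1+\gamma)}=C.\qedhere
\]
\end{proof}

Now consider any set $U\subseteq V$.
We always write
\[
 \mu(U)=m=q+\theta,\qquad\text{where $q$ is an integer and }0\le\theta<1.
\]
For $v\in U$, let $U_v=U\cap N(v)$ and $a(v)=a_U(v)=\mu(U\setminus U_v)$.
Thus $0<a(v)\le1$ and $\mu(U_v)=m-a(v)$.
An \emph{independent triple} is an ordered triple of vertices, not necessarily distinct, any two of which miss each other.
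Let $\tau(U)$ be the number of independent triples in~$U$ divided by~$b^3$, and let $E(U)$ be the edge set of~$G[U]$.
Counting the triples $(w,u,v)\in U^3$ in which $w$ misses both $u$ and~$v$, according to whether $uv$ is an edge, gives
\begin{equation}\label{eqn:paths}
 \int_Ua^2=\tau(U)+\frac2{b^2}\sum_{e\in E(U)}D_2(e,U).
\end{equation}
Finally, with $y_+=\max\{y,0\}$, define
\[
 \sigma(U)=q+\theta^3-\tau(U)\qquad\text{and}\qquad W(U)=\int_U(1-a)(a-\theta)_+.
\]

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We begin with the bound on independent triples, whose proof is given in Section~\ref{sec:key}.

\begin{lma}\label{lma:key}
Every $U\subseteq V$ satisfies $\sigma(U)\ge2W(U)\ge0$.
Moreover, if $\sigma(U)=0$, then $\sigma(U_v)=0$ for all $v\in U$, and $U$ contains at least $q-1$ blocks.
\end{lma}

Next we turn this into an inequality that is linear in the~$D_j$, and can therefore be summed over cliques.

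\begin{lma}\label{lma:edges}
Let $s$ be a positive integer and let $U\subseteq V$ have mass at least $s+1+\gamma$.
For $e\in E(U)$ and $y>0$, put
\[
 f_y(e)=D_0(e,U)-s+\frac s{2y}\big(2-D_1(e,U)\big)+\frac{s(s+y)}{y(1+y)}D_2(e,U).
\]
Then $\sum_{e\in E(U)}f_\gamma(e)\ge0$, with equality only if $\sigma(U)=0$.
\end{lma}

\begin{proof}
For an edge $e=uv$, write $D_j=D_j(e,U)$.
Then
\begin{equation}\label{eqn:edge}
 D_0+D_1+D_2=m\qquad\text{and}\qquad D_1+2D_2=a(u)+a(v)\le2.
\end{equation}

Suppose first that $q\ge s+2$.
Then $D_0\ge s$ and $D_1\le2$, so $f_\gamma(e)\ge0$ for every edge.
If the sum is zero, then $D_1=2$ and $D_2=0$ for every edge.
As $G[U]$ has no isolated vertex, $a=1$ on~$U$, and so $\tau(U)=m$ by~\eqref{eqn:paths}.
Thus $\sigma(U)\le0$, and $\sigma(U)=0$ by Lemma~\ref{lma:key}.

Otherwise $m=s+1+\theta$ with $\gamma\le\theta<1$.
Both $1/y$ and $(s+y)/(1+y)$ are non-increasing in~$y$, so $f_\gamma(e)\ge f_\theta(e)$.
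Eliminating $D_0$ and $D_1$ by~\eqref{eqn:edge}, we get
\[
 f_\theta(uv)=AD_2+\frac B2\big(2-a(u)-a(v)\big)-(1-\theta),
\]
where
\[
 A=\frac{m(m-1)}{\theta(1+\theta)}\qquad\text{and}\qquad B=1+\frac{m-1}\theta.
\]
Note that $A\ge m/\theta>B>0$.
A vertex~$v$ lies in $(m-a(v))b$ edges of~$G[U]$, so \eqref{eqn:paths} gives
\[
 \frac2{b^2}\sum_{e\in E(U)}f_\theta(e)=\int_UP(a)-A\tau(U),
\]
where $P(y)=Ay^2+\big(B(1-y)-(1-\theta)\big)(m-y)$.
The quadratic~$P$ has leading coefficient $A+B$, and
\begin{align*}
 P(1)&=A-(1-\theta)(m-1)=A(q+\theta^3)/m,\\
 P(\theta)-P(1)&=(1-\theta)\Big(\frac{(m-1)(m-\theta)}\theta+m-1-A(1+\theta)\Big)=0.
\end{align*}
Hence $P(y)=A(q+\theta^3)/m-(A+B)(1-y)(y-\theta)$.
By Lemma~\ref{lma:key},
\[
 \frac2{b^2}\sum_{e\in E(U)}f_\theta(e)\ge A\sigma(U)-(A+B)W(U)\ge\frac{A-B}2\,\sigma(U)\ge0.
\]
Since $A>B$, both assertions follow.
\end{proof}

We can now compare the numbers of cliques of different orders.
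The next theorem extends Theorems~5.1, 6.4 and~9.1 of~\cite{Lo}.
It implies Theorem~\ref{thm:main}, because $g_1(\beta)=1$, $g_2(\beta)n^2=\delta n/2\le k_2$, and $g_r(\beta)=0$ for $r>p+1$.

\begin{thm}\label{thm:ratio}
Let $G$ be a graph of order~$n$ with minimum degree at least $(1-\beta)n$.
Then, for $2\le t\le p$,
\[
 \frac{k_{t+1}(G)}{g_{t+1}(\beta)n^{t+1}}\ge\frac{k_t(G)}{g_t(\beta)n^t}.
\]
If $(n,\beta)$ is feasible and $G\in\mathcal G(n,\beta)$, then both sides equal~$1$.
Otherwise the inequality is strict.
\end{thm}

\begin{proof}
Let $s$ and $C$ be as in Lemma~\ref{lma:h}.
By~\eqref{eqn:link}, Lemma~\ref{lma:edges} applies to $U=N(Q)$ for each $(t-2)$-clique~$Q$.
Add up the resulting inequalities, and group the pairs $(Q,e)$ according to the $t$-clique $T=Q\cup e$.
A vertex contributes to $D_j(e,N(T\setminus e))$ precisely when it misses exactly $j$ vertices of~$T$ and these all lie in~$e$.
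For $j=0,1,2$, a given set of $j$ vertices of~$T$ lies in $\binom t2$, $t-1$ and $1$ edges of~$T$ respectively.
Therefore
\begin{equation}\label{eqn:sum}
 \sum_{T\in\mathcal K_t}\bigg(\binom t2\big(D_0(T)-s\big)+\frac{s(t-1)}{2\gamma}\big(t-D_1(T)\big)+\frac{s(s+\gamma)}{\gamma(1+\gamma)}D_2(T)\bigg)\ge0.
\end{equation}
Here $D_0(T)-s=x(T)-(1-\gamma)$, so Lemma~\ref{lma:excess} shows that the left side is at most
\[
 \sum_{T\in\mathcal K_t}\bigg(Cx(T)-(1-\gamma)\binom t2\bigg)
 =C(t+1)\bigg(\frac{k_{t+1}}b-\frac{h_{t+1}}{h_t}k_t\bigg).
\]
This identity uses $\sum_TD_0(T)=(t+1)k_{t+1}/b$ and Lemma~\ref{lma:h}.
The required inequality follows.

The members of $\mathcal G(n,\beta)$ were dealt with in~\eqref{eqn:h}.
Conversely, suppose that equality holds for some~$t$.
Then $D_2(T)=x(T)$ for all $T\in\mathcal K_t$.
Every vertex lies in a $t$-clique, so $G$ is $\delta$-regular by Lemma~\ref{lma:excess}.
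Equality also holds in~\eqref{eqn:sum}, so $\sigma(N(Q))=0$ for every $(t-2)$-clique~$Q$.
By Lemma~\ref{lma:key}, each such $N(Q)$ contains at least $s$ blocks, and $\sigma(N(Q))=0$ for all larger cliques~$Q$ as well.

Let $\ell$ be the number of blocks in~$G$.
Choose one vertex from each of $\min\{\ell,t-2\}$ blocks, and extend this clique to a $(t-2)$-clique~$Q$.
The blocks in $N(Q)$ are disjoint from~$Q$, so $\ell\ge\min\{\ell,t-2\}+s$.
As $s\ge1$, it follows that $\ell\ge t-2+s=p-1$.

Take blocks $V_1,\dots,V_{p-1}$, and let $V_0$ consist of the other $(1+\gamma)b$ vertices.
Then $G[V_0]$ is $\gamma b$-regular.
Given $v\in V_0$, form a $p$-clique~$Q$ from~$v$ and one vertex of each of $V_1,\dots,V_{p-1}$.
The set $N(Q)=N(v)\cap V_0$ has mass $\gamma\le1$, so $\sigma(N(Q))=0$ says that $\tau(N(Q))=\gamma^3$.
In other words, $N(v)\cap V_0$ is independent.
Thus $G[V_0]$ has no triangle, $(n,\beta)$ is feasible and $G\in\mathcal G(n,\beta)$.
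\end{proof}

\section{Proof of Lemma~\ref{lma:key}}\label{sec:key}

We use two estimates, both valid for every $U\subseteq V$.
The first is Chase's deletion inequality~\cite{Chase}, in the form of \cite[Lemma~3.1]{CGLTY}.

\begin{clm}\label{clm:chase}
$\displaystyle\int_U\big(\tau(U)-\tau(U_v)\big)\,dv\le\int_Ua^3$.
\end{clm}

\begin{proof}
Multiply both sides by~$b^4$.
The left side then counts the $(v,v_1,v_2,v_3)\in U^4$ such that $(v_1,v_2,v_3)$ is an independent triple and $v$ misses some~$v_i$.
The right side counts the $(w,u_1,u_2,u_3)\in U^4$ such that $w$ misses every~$u_i$.
Map the first set to the second by
\[
 (v,v_1,v_2,v_3)\mapsto
 \begin{cases}
 (v_1,v,v_2,v_3)&\text{if $v$ misses $v_1$,}\\
 (v_2,v_3,v_1,v)&\text{if $v$ misses $v_2$ but not $v_1$,}\\
 (v_3,v_1,v,v_2)&\text{otherwise.}
 \end{cases}
\]
In the first case $u_2u_3\notin E$.
In the second, $u_2u_3\in E$ and $u_1u_2\notin E$.
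In the third, both pairs are edges.
So the image determines the case, and the map is injective.
\end{proof}

For the second estimate, put
\[
 F(U)=\sigma(U)-2W(U)\qquad\text{and}\qquad Z(U)=\int_U(a-\theta)_+.
\]

\begin{clm}\label{clm:crude}
$F(U)\ge\theta\big((2q-1)(1-\theta)-2Z(U)\big)$.
\end{clm}

\begin{proof}
By~\eqref{eqn:paths} we have $\tau(U)\le\int_Ua^2$, so
\[
 F(U)+2\theta Z(U)\ge q+\theta^3-\int_U\big(a^2+2(1-\theta-a)(a-\theta)_+\big).
\]
The integrand is at most $\theta^2$ where $a\le\theta$, and equals $\theta^2+(1-\theta)^2-(1-a)^2$ elsewhere.
Hence the right side is at least
\[
 q+\theta^3-(q+\theta)\big(\theta^2+(1-\theta)^2\big)=\theta(1-\theta)(2q-1+\theta),
\]
which gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:key}]
We show that $F(U)\ge0$ by induction on~$|U|$.
The lemma is trivial for the empty set, so let $m>0$.

Let $L=\{v\in U:a(v)>\theta\}$.
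For $v\in U\setminus L$, the mass of~$U_v$ has integer part~$q$ and fractional part $\theta-a(v)$.
For $v\in L$, it has integer part $q-1$ and fractional part $\theta_v=1+\theta-a(v)$.
Expanding the cubes gives
\[
 \big(\sigma(U)+\tau(U)\big)-\big(\sigma(U_v)+\tau(U_v)\big)=a(v)^3+c(v),
\]
where
\[
 c=\begin{cases}
 3\theta a(\theta-a)&\text{on }U\setminus L,\\
 3(1+\theta)(1-a)(a-\theta)&\text{on }L.
 \end{cases}
\]
Integrate over~$U$ and apply Claim~\ref{clm:chase}.
Since $c\ge0$, and $\sigma(U_v)\ge0$ by induction, we obtain
\begin{equation}\label{eqn:step}
 m\sigma(U)\ge\int_U\big(\sigma(U_v)+c(v)\big)\,dv\ge\int_L\sigma(U_v)\,dv+3(1+\theta)W(U).
\end{equation}
We estimate the two parts of $\sigma(U_v)=F(U_v)+2W(U_v)$ separately.

Let $v\in L$ and put $R=(2q-3)(a(v)-\theta)-2Z(U_v)$.
Then $F(U_v)\ge0$ by induction, and $F(U_v)\ge\theta_vR$ by Claim~\ref{clm:crude}.
As $0\le1-a(v)\le\theta_v$, these two bounds imply $F(U_v)\ge(1-a(v))R$.
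Therefore
\begin{equation}\label{eqn:F}
 \int_LF(U_v)\,dv\ge(2q-3)W(U)-2\int_L\big(1-a(v)\big)Z(U_v)\,dv.
\end{equation}

For $u,v\in U$, let $z(u,v)=\big(q-1-\mu(U_u\cap U_v)\big)_+$ if $uv\in E$, and $z(u,v)=0$ otherwise.
This function is symmetric.
It vanishes when $u\notin L$, because then $\mu(U_u\cap U_v)\ge\mu(U_u)-1\ge q-1$.
For $v\in L$ and $u\in U_v$, we have
\[
 \big(a_{U_v}(u)-\theta_v\big)_+=z(u,v)\qquad\text{and}\qquad a_{U_v}(u)\le a(u).
\]
In particular, $Z(U_v)=\int_Lz(u,v)\,du$ for $v\in L$.
By the symmetry of~$z$,
\begin{equation}\label{eqn:W}
 \int_LW(U_v)\,dv\ge\int_L\int_L\big(1-a(u)\big)z(u,v)\,du\,dv=\int_L\big(1-a(u)\big)Z(U_u)\,du.
\end{equation}
When twice \eqref{eqn:W} is added to~\eqref{eqn:F}, the terms in~$Z$ cancel, leaving $\int_L\sigma(U_v)\,dv\ge(2q-3)W(U)$.
So \eqref{eqn:step} yields
\[
 m\sigma(U)\ge(2q+3\theta)W(U)\ge2mW(U),
\]
and the induction is complete.

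Now suppose that $\sigma(U)=0$; here we argue as in \cite[Lemma~3.2]{CGLTY}.
By~\eqref{eqn:step}, every $v\in U$ has $\sigma(U_v)=0$ and $c(v)=0$, and the latter means that $a(v)\in\{\theta,1\}$.
It remains to find the blocks.
\begin{enumerate}
\item[(i)] If $\theta=0$, then $a=1$ on~$U$ and $\tau(U)=m$.
By~\eqref{eqn:paths}, no vertex of~$U$ misses both ends of an edge of~$G[U]$.
So the $b$ vertices missed by any $v\in U$ form a block inside~$U$, and $U$ is a union of $q$ blocks.
\item[(ii)] If $a(v)=\theta$ for some $v\in U$, then $U_v$ has mass~$q$, and it is a union of $q$ blocks by~(i).
\item[(iii)] Otherwise $\theta>0$ and $a=1$ on~$U$, so $\int_Ua^2-\tau(U)=\theta-\theta^3>0$.
By~\eqref{eqn:paths}, some vertex of~$U$ misses both ends of an edge $uv\in E(U)$, whence $a_{U_v}(u)<1$.
Since $\sigma(U_v)=0$ and $\mu(U_v)=q-1+\theta$, this forces $a_{U_v}(u)=\theta$.
By~(ii), $U_v$ contains $q-1$ blocks.
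\end{enumerate}
In each case $U$ contains at least $q-1$ blocks.
\end{proof}

\end{document}
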